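# The number of favourite sites of a one-dimensional random walk in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Révész asked how many favourite (most visited) sites a random walk can have infinitely often. We answer this question for Sinai's walk, and more generally for every nearest-neighbour walk on $\mathbb Z$ in a uniformly elliptic i.i.d. environment with local drifts of both signs. The answer is two or three, and an explicit series decides which. It is three for lattice environments and two for environments with a bounded density. For two-valued environments it depends on Diophantine properties of the two values.

## 1. Introduction

Let $(\omega_v)_{v\in\mathbb Z}$ be i.i.d. with law $P$, and assume that for some $\varepsilon>0$,
$$
\varepsilon\le\omega_0\le1-\varepsilon,\qquad P(\omega_0>\tfrac12)>0,\qquad P(\omega_0<\tfrac12)>0. \tag{1}
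$$
Under $P_\omega$, the walk $(X_n)$ starts at $0$ and steps from $v$ to $v+1$ with probability $\omega_v$, and to $v-1$ otherwise. Write $\mathbb P$ for the joint law, and put $\rho_v=(1-\omega_v)/\omega_v$. If $E\log\rho_0=0$, the walk is recurrent and is called Sinai's walk. Otherwise it is transient [So].

Let $\xi(n,v)=\#\{0\le k\le n:X_k=v\}$. Let $F(n)$ be the set of *favourite sites*, those maximising $\xi(n,\cdot)$. The problem of Erdős and Révész [ER1] is to find
$$K=\limsup_{n\to\infty}\#F(n).$$

### Previous results

For simple symmetric random walk on $\mathbb Z$, Erdős and Révész conjectured that $K=2$. Tóth [T] proved $K\le3$, and Ding and Shen [DS] proved $K=3$. Hao, Li, Okada and Zheng [HLOZ] proved $K=3$ on $\mathbb Z^2$. One has $K=\infty$ on $\mathbb Z^d$ for $d\ge3$ [ER2] and for the asymmetric walk on $\mathbb Z$ [ZHS].

Two other questions of Erdős and Révész have been settled for Sinai's walk. Hu and Shi [HS] proved that its favourite sites are transient. Shi and Zindy [SZ] proved that they can lie far from where the walk spends most of its time.

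The closest result on their number in a random environment is due to Chen, de Raphélis and Hu [CRH]. They determine $K$, which is at most three, for randomly biased walks on trees in a regime where the favourites eventually stay in one fixed finite set. On $\mathbb Z$ the favourites move through infinitely many valleys. To our knowledge, even $K<\infty$ was not known under (1).

### Results

Define the potential $V$ and the reversible measure $\mu$ by
$$V(0)=0,\quad V(v)-V(v-1)=\log\rho_v,\quad \mu(v)=e^{-V(v-1)}+e^{-V(v)}=e^{-V(v)}/\omega_v .$$
Let $p(u,v)$ be the probability, given $\omega$, that the walk started at $u$ hits $v$ before returning to $u$. For a triple $x<y<z$, put
$$
\Delta(x,y,z)=\log\frac{\max_{x-1\le v\le z+1}\mu(v)}{\min\{\mu(x),\mu(y),\mu(z)\}},\qquad 
\gamma(x,y,z)=\sqrt{p(y,x)\,p(y,z)} .
$$
Both are explicit functions of $\omega_{x-1},\dots,\omega_{z+1}$; see (2) below. With $\log^+t=\log\max(t,1)$ and $1/0=\infty$, set
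$$
I=\sum_{x<0<z}E\,\log^+\!\Big(\gamma(x,0,z)\,\log\frac1{\Delta(x,0,z)}\Big)\in[0,\infty].
$$

**Theorem.** *Assume (1). Then $\mathbb P$-almost surely, $K=2$ if $I<\infty$, and $K=3$ if $I=\infty$.*

**Corollary.** *Assume (1).*

*(a) If the law of $\log\rho_0$ has atoms $a_1,\dots,a_k$ (with $k\ge1$ and repetitions allowed) whose sum is zero, then $K=3$. This includes every law supported on a lattice $h\mathbb Z$.*

*(b) Let $Q(\delta)=\sup_sP(|\omega_0-s|\le\delta)$. If $\int_1^\infty Q(e^{-t})^2\,dt/t<\infty$, then $K=2$. This includes every law with a bounded density.*

*(c) Suppose $\log\rho_0$ takes two values $-a<0<b$. Then $K=3$ if $b/a$ is rational, and $K=2$ if $b/a$ is irrational and not a Liouville number. For Sinai's walk with these two values, $K=2$ for Lebesgue-almost every $(a,b)$, whereas $K=3$ on a dense $G_\delta$ set of $(a,b)$.*

Thus the Erdős–Révész conjecture, which is false for simple random walk, holds in smooth random environments and fails in lattice ones. Environments whose drift has only one sign are not treated here.

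### Method

We use the valley idea of Gantert, Kochler and Pène [GKP]. They show that, at infinitely many scales $L$, the potential forms a valley which confines Sinai's walk for an exponentially long time. Summing return probabilities over that time gives recurrence of non-reversible planar processes driven by the walk. Valleys with prescribed features are also used in [SZ].

We apply this idea to the planar process $(\xi(n,x)-\xi(n,y),\ \xi(n,z)-\xi(n,y))$, with $x,y,z$ at the bottom of a valley. At the $m$-th visit to $y$, it is at the origin with probability of order $\gamma/m$, as long as $\gamma^{-2}\ll m\le\Delta^{-2}$. This explains the quantity $\gamma\log(1/\Delta)$.

Our valleys need a prescribed microscopic bottom, so their probability may tend to zero and must be estimated up to a constant factor. We must also show that three favourites arise in no other way. The local time estimates use stacks of moves as in [W], and are close in spirit to the Ray–Knight methods of [T, DS].

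## 2. Preliminaries

Reflection preserves $I$, so we assume $E\log\rho_0\le0$. Constants $c,C>0$ depend only on the law of $\omega_0$. Unless stated otherwise, $L$ is a large integer. Put
$$B=\log(1/\varepsilon),\qquad D=4B+2,\qquad \eta_L=e^{-L/5},\qquad W_L=[e^L,e^{L+1}].$$
Fix $\alpha>0$ such that both $\log\rho_0\ge\alpha$ and $\log\rho_0\le-\alpha$ have positive probability.

### The potential

We have $|V(v)-V(v-1)|\le B$ and $e^{-V(v)}\le\mu(v)\le e^{B-V(v)}$. The standard network formulas [Z] are
$$
\frac1{p(u,v)}=\mu(u)\sum_{u\wedge v\le i<u\vee v}e^{V(i)},\qquad 
P^v_\omega(\text{hit }l\text{ before }r)=\frac{\sum_{v\le i<r}e^{V(i)}}{\sum_{l\le i<r}e^{V(i)}} . \tag{2}
$$
In particular, $\mu(u)p(u,v)=\mu(v)p(v,u)$, and $p(u,v)\le e^{V(u)-V(i)}$ for each $i$ in the first sum. Also $p(u,v)\le1-\varepsilon$.

If $\Delta(x,y,z)\le1$, then
$$
\min_{[x,z]}V\ge V(y)-B-1,\qquad V(x),V(z)\le V(y)+B+1,\qquad y-x\le \frac e{p(y,x)},\quad z-y\le\frac e{p(y,z)}. \tag{3}
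$$
The last two bounds use $\mu(y)e^{V(i)}\ge\mu(y)/\mu(i)\ge1/e$.

The *outer walks* of a triple are
$$S^-_j=V(x-2-j)-V(x-2),\qquad S^+_j=V(z+1+j)-V(z+1),\qquad j\ge0 .$$
They are independent of each other and of $(\omega_{x-1},\dots,\omega_{z+1})$.

For a random walk $S$ with increments distributed as $\log\rho_0$ or as $-\log\rho_0$, let
$$N(S)=\#\{j\ge0:\ S_j\le D,\ \min_{i\le j}S_i\ge-D\}.$$
From any point of $[-D,D]$, the walk falls below $-D$ in a bounded number of steps with probability at least $c$. Hence $EN(S)\le C$. By (3) and the independence of the two half-lines,
$$\sum_{x<0<z}P(\Delta(x,0,z)\le1)<\infty. \tag{4}$$

**Recurrent case.** Start $S$ at bounded distance from the lower end of an interval of large length $h$. Optional stopping for $S_j$ and $S_j^2-j\operatorname{Var}(\log\rho_0)$ gives
$$P(\text{exit at the top})\le C/h,\qquad E(\text{exit time})\le Ch. \tag{5}$$
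If the initial distance is at least $\alpha$, the probability in (5) is also at least $c/h$.

**Transient case.** Let $\kappa>0$ solve $E\rho_0^\kappa=1$. Let $\tilde P$ be the product law obtained by reweighting each site by $\rho^\kappa$. Under $\tilde P$, the potential has positive drift. The exponential martingales give
$$P(\sup_{i\ge0}V(i)\ge h)\le e^{-\kappa h},\qquad \tilde P(\inf_{i\ge0}V(i)\le-h)\le e^{-\kappa h}. \tag{6}$$
Suppose an event $G$ requires $V$ to reach $[h,\infty)$ and is determined at the first time it does so. Changing measure at that time gives
$$P(G)\ge e^{-\kappa(h+B)}\tilde P(G). \tag{7}$$

Put $Y_v=\sum_{i\ge v}e^{V(i)-V(v)}$. We use the bound $P(Y_0>t)\le Ct^{-\kappa}$, due to Kesten [Ke] and, in the lattice case, Grincevičius [Gr]. By (2), the walk from $v$ never returns to $v$ with probability $\omega_v/Y_v$. Consequently
$$Ee^{-s/Y_v}\le Cs^{-\kappa},\qquad P_\omega(\xi(\infty,v)\ge m)\le e^{-\varepsilon(m-1)/Y_v}. \tag{8}$$

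### Arrows, traces and stacks

Given $\omega$, place at each site $v$ an independent sequence of i.i.d. arrows, each pointing right with probability $\omega_v$. On its $k$-th visit to $v$, the walk follows the $k$-th arrow. The *data* at $v$ consist of $\omega_v$ and these arrows. They are i.i.d. under $\mathbb P$.

Let $\Lambda$ be a finite set of at least two sites. Run the walk in $[\min\Lambda,\max\Lambda]$ from the point nearest to $0$, treating an arrow that leaves this interval as an instruction to stay put. Its successive visits to $\Lambda$ form the *trace* on $\Lambda$. The visits of $X$ to $\Lambda$ are an initial segment of the trace, and are the whole trace in the recurrent case.

The trace is an irreducible Markov chain. It moves from $v$ to a neighbour $v'$ in $\Lambda$ with probability $p(v,v')$, and otherwise holds. Its successive moves from $v$, including holds, form an i.i.d. sequence, the *stack* at $v$. Different stacks are independent.

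Finally, Stirling's formula gives, uniformly in $0<p\le1-\varepsilon$,
$$
\Pr(\mathrm{Bin}(n-1,p)=k)\le \frac C{\sqrt{np}},\qquad \Pr(\mathrm{Bin}(n-1,p)=k)\ge \frac{c_R}{\sqrt{np}}. \tag{9}
$$
The upper bound holds for all $n\ge1$ and all $k$. The lower bound holds when $|k-np|\le R\sqrt{np}$ and $np\ge C_R$.

## 3. Ties in a fixed environment

In this section $\omega\in[\varepsilon,1-\varepsilon]^{\mathbb Z}$ is arbitrary. Estimates for traces hold for every starting state, which counts as a visit.

**Lemma 1.** *Let $\#\Lambda\le4$, $u\in\Lambda$ and $k,m\ge1$. For $v\ne u$, let $v'$ be the neighbour of $v$ in $\Lambda$ in the direction of $u$. The probability that, at its $k$-th visit to $u$, the trace has visited every other site of $\Lambda$ exactly $m$ times is at most*
$$C\prod_{v\ne u}\sqrt{p(v,v')/m}.$$

*Proof.* On this event, the $m$-th entry of the stack at each $v\neq u$ is a move to $v'$. Moreover, the numbers of moves $v\to v'$ and $v'\to v$ made so far differ by at most one.

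Reveal the stacks outwards from $u$. The stack at $v'$ determines the number of moves $v'\to v$, because we know how many of its entries have been used. So the number of moves to $v'$ among the first $m-1$ entries at $v$ must take one of three known values. By (9), the two requirements at $v$ have conditional probability at most $Cp/\sqrt{mp}$, where $p=p(v,v')$. ∎

**Lemma 2.** *Almost surely, the following holds for all large $L$. If $|v|,|w|\le e^{L^2}$, $p(v,w)\ge\eta_L$, and $\xi(n,v)\ge\max\{\xi(n,w),e^L\}$ for some $n$, then $\mu(w)<e^{\eta_L}\mu(v)$.*

*Proof.* Suppose $p(v,w)\ge\eta_L$ and $\mu(w)\ge e^{\eta_L}\mu(v)$. For $m\ge e^L$, reversibility gives
$$p(v,w)-p(w,v)\ge\eta_L^2/2\ge m^{-2/5}/2 .$$
In the trace on $\{v,w\}$, let $U$ count moves to $w$ among the first $m-1$ entries at $v$. Let $U'$ count moves to $v$ among the first $m$ entries at $w$.

If $\xi(n,v)=m\ge\xi(n,w)$ for some $n$, then $U\le U'+1$. Since $U-U'$ has mean at least $m^{3/5}/2-1$, Hoeffding's inequality bounds this probability by $\exp(-cm^{1/5})$. The bound is summable over $m\ge e^L$, over $v,w$, and over $L$. Apply Borel–Cantelli. ∎

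For a triple $x<y<z$, call $\{x-1,x,y,z,z+1\}$ its *five sites*. For the trace on these sites, let $E_m(i,i')$ be the following event. At the $m$-th visit to $y$, the sites $x$ and $z$ have been visited exactly $m+i$ and $m+i'$ times, and each of $x-1$ and $z+1$ at most $m$ times. Write $E_m=E_m(0,0)$.

**Lemma 3.** *If $C\gamma^{-2}\le m\le\Delta^{-2}$ and $i,i'\in\{-1,0,1\}$, then $E_m(i,i')$ has probability at least $c\gamma/m$.*

*Proof.* Put $a=p(y,x)$, $a'=p(x,y)$ and $b=p(y,z)$. Then $am$ and $bm$ are at least $\gamma^2m$, hence large. Also $|a'-a|\le2\Delta a\le2am^{-1/2}$.

Let $j$ and $j'$ count moves to $x$ and to $z$ among the first $m-1$ entries at $y$. By Chebyshev's inequality, with probability at least $1/2$,
$$|j-(m-1)a|\le2\sqrt{am},\qquad |j'-(m-1)b|\le2\sqrt{bm}.$$
Condition on such a stack at $y$. The requirements on the two sides of $y$ are now independent. It suffices to show that those on the left have probability at least $c\sqrt{a/m}$, since the right side is symmetric.

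By the $m$-th visit to $y$, the number $k$ of moves $x\to y$ is $j+1$ if the chain starts to the left of $y$, and $j$ otherwise. Put $n=m+i$. The site $x$ has exactly $n$ visits if and only if the $n$-th entry of its stack is its $k$-th move to $y$. Since $|k-1-na'|\le C\sqrt{na'}$, (9) shows that this has probability
$$a'\Pr(\mathrm{Bin}(n-1,a')=k-1)\ge c\sqrt{a/m}.$$

Given this event, the number $M$ of moves $x\to x-1$ is binomial with parameters $n-k$ and $(1-\omega_x)/(1-a')$. We have
$$n-k\le m(1-a')+C\sqrt m,\qquad 1-\omega_x=\omega_{x-1}\frac{\mu(x-1)}{\mu(x)}\le\omega_{x-1}+2m^{-1/2}.$$
So, for a suitable constant $C_0$, Chebyshev's inequality gives $M+1\le m\omega_{x-1}+C_0\sqrt m$ with conditional probability at least $1/2$.

Independently, by (9), the first $m$ entries at $x-1$ include at least $m\omega_{x-1}+C_0\sqrt m$ moves to $x$ with probability at least $c$. The chain has made at most $M+1$ moves $x-1\to x$, and its last visit to $x-1$, if any, ended with such a move. When both events hold, $x-1$ has therefore been visited at most $m$ times. ∎

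Say that the trace on $\{x,y,z\}$ *ties at level $m$* if at some time it has visited each of the three sites exactly $m$ times.

**Lemma 4.** *Let $L$ be large.*

*(a) If $\gamma\ge1/L$, $\Delta\le e^{-L}$ and $1\le t\le L$, then with probability at least $ct/L$, the event $E_m$ occurs for some $m\in[e^L,e^{L+t}]$.*

*(b) If $\gamma\ge e^{-L/12}$ and $\Delta\le e^{-L/6}$, then the probability of a tie at some level in $W_L$ is at most $C\min(\gamma,1/L)$.*

*Proof.* In both cases $\Delta\le1$. By Lemma 1 and reversibility, a tie at level $m$ has probability at most $C\gamma/m$.

(a) Let $\nu$ count the $m\in[e^L,e^{L+t}]$ for which $E_m$ occurs. Lemma 3 gives $E_\omega\nu\ge c\gamma t$. Lemma 1 and the Markov property at the $m$-th visit to $y$ give $P_\omega(E_m\cap E_{m+n})\le C\gamma^2/(mn)$. Therefore
$$E_\omega\nu^2\le C\gamma t(1+\gamma L)\le C\gamma^2tL .$$
Now use $P_\omega(\nu>0)\ge(E_\omega\nu)^2/E_\omega\nu^2$.

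(b) The expected number of tie levels in $[e^L,e^{L+2}]$ is at most $C\gamma$. This proves the first bound.

For the second, restart the chain at its first tie with level in $W_L$, say at level $m_0$ and state $u$. Put $i=1_{u=x}-1_{u=y}$ and $i'=1_{u=z}-1_{u=y}$. For the restarted chain, $E_m(i,i')$ produces a tie at level $m_0+m-1_{u=y}$. Sum Lemma 3 over $Ce^{L/6}\le m\le e^{L/3}$. The conditional expected number of further tie levels below $e^{L+2}$ is at least $c\gamma L$. Hence a tie in $W_L$ has probability at most $C/L$. ∎

## 4. Upper bounds

By ellipticity, $\max_v\xi(n,v)\to\infty$ almost surely. Call $n$ an *$L$-time* if this maximum lies in $W_L$.

**Lemma 5.** *There are a constant $\beta$ and sets $Z_L$, depending only on $\omega$, with the following property. Almost surely, for all large $L$, we have $\#Z_L\le L^\beta$, $Z_L\subset[-e^{CL},e^{CL}]$, and $F(n)\subset Z_L$ at every $L$-time.*

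*Proof. Recurrent case.* Let
$$r_L=\min\{v>0:V(v)-\min_{[0,v]}V\ge2L\},\qquad l_L=\max\{v<0:V(v)-\min_{[v,0]}V\ge2L\},$$
and take $Z_L=[l_L,r_L]$. Over each block of length $L^2$, read in either direction, the potential rises by $2L$ with probability at least $c$. Thus
$$P(r_L>n)+P(l_L<-n)\le Ce^{-cn/L^2}, \tag{10}$$
and eventually $Z_L\subset[-L^3,L^3]$.

If $u$ minimises $V$ on $[0,r_L]$, then $p(u,r_L+1)\le e^{-2L}$. So the probability of passing $r_L$ after at most $e^{L+1}$ visits to $u$ is at most $e^{1-L}$. The same holds on the left. Apply Borel–Cantelli.

*Transient case.* Let $R_L$ be the largest $v\ge0$ such that all local times are at most $e^{L+1}$ when the walk first hits $v$. We claim that
$$\mathbb ER_L\le Ce^{\kappa L}. \tag{11}$$
Set $t_0=0$ and $t_{k+1}=1+\min\{v>t_k:V(v)-\min_{[t_k,v]}V\ge L+2\}$. The gaps $t_{k+1}-t_k$ are i.i.d.

The excursions of $V$ between descending ladder times have finite mean length. By (7), each rises by $L+2$ with probability at least $ce^{-\kappa L}$, because under $\tilde P$ the potential stays positive forever with positive probability. Wald's identity gives $Et_1\le Ce^{\kappa L}$.

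Each $[t_k,t_{k+1})$ contains a site $u$ with $p(u,t_{k+1})\le e^{-L-2}$. By the strong Markov property, $P_\omega(R_L\ge t_k)\le e^{-k}$. Hence $\mathbb ER_L\le\sum_ke^{-k}Et_1$, which proves (11).

It follows that eventually $R_L\le L^2e^{\kappa L}$. The walk spends finite time in $(-\infty,1]$, so those sites are eventually not favourites. Take
$$Z_L=\{v\in[2,L^2e^{\kappa L}]:Y_v\ge e^L/L^2\}.$$
By (8), the probability that another site of this interval is visited $e^L$ times is at most $L^2e^{\kappa L-\varepsilon L^2/2}$, which is summable. Finally $E\#Z_L\le CL^{2+2\kappa}$, so eventually $\#Z_L\le L^{4+2\kappa}$. ∎

Put $\beta'=6\beta+5$. Call a triple *$L$-flat* if $\Delta\le e^{-L/6}$ and $p(y,x),p(y,z)\ge L^{-\beta'}$.

**Proposition 6.** *Almost surely, for all large $L$, there are at most three favourites at every $L$-time. If there are three, they form an $L$-flat triple. In particular, $K\le3$.*

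*Proof.* Fix a typical $\omega$. Apply Lemma 1 to a set of favourites, with $u$ the one visited last. The probability that four sites of $Z_L$ are simultaneously favourites at an $L$-time is at most
$$CL^{4\beta}\sum_{m\in W_L}m^{-3/2},$$
which is summable in $L$.

For three favourites, the cases in which one of the two factors $p(v,v')$ is below $L^{-6\beta-4}$ have total probability at most $CL^{3\beta}L^{-3\beta-2}$. This too is summable. So we may assume both factors are at least $L^{-6\beta-4}$.

Lemma 2 gives $\mu(v')\le e^{\eta_L}\mu(v)$, so $p(v',v)\ge p(v,v')/e$. Hence both escape probabilities across each of the pairs $\{x,y\}$ and $\{y,z\}$ are at least $L^{-\beta'}$.

Lemma 2, applied at $x$ and at $z$, now gives $\mu(y)\le e^{\eta_L}\min\{\mu(x),\mu(z)\}$. For $w\in[x-1,z+1]\setminus\{y\}$ we have $p(y,w)\ge\varepsilon L^{-\beta'}$, so it also gives $\mu(w)\le e^{\eta_L}\mu(y)$. Thus $\Delta\le2\eta_L\le e^{-L/6}$. ∎

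**Proposition 7.** *If $I<\infty$, then $K\le2$ almost surely.*

*Proof.* Put
$$s_L=\sum_{x<0<z}E\big[\min(\gamma,1/L);\ \Delta\le e^{-L/6}\big],$$
where $\gamma$ and $\Delta$ refer to $(x,0,z)$. We have
$$\sum_{1\le L\le6\log(1/\Delta)}\min(\gamma,1/L)\le C+\log^+\big(\gamma\log(1/\Delta)\big).$$
Together with (4) and $I<\infty$, this gives $\sum_Ls_L<\infty$.

Let $T_L(x,y,z)$ be the event that the triple is $L$-flat and its trace ties at a level in $W_L$. It depends only on the data in $[x-1,z+1]$. By Lemma 4(b), for each $y$,
$$\sum_{x,z:\,x<y<z}\mathbb P(T_L(x,y,z))\le Cs_L. \tag{12}$$
For large $L$, three favourites at an $L$-time satisfy $T_L$. We find further necessary conditions which allow us to sum over $y$ while losing only a constant factor. Borel–Cantelli then finishes the proof.

*Recurrent case.* By (2) and (3), $V$ oscillates by $O(\log L)$ on $[x,z]$ when the triple is $L$-flat. An interval of length $L^2$ consists of $L$ blocks of length $L$, on each of which $V$ rises by $\sqrt L$ with probability at least $c$. So its oscillation is below $\sqrt L$ with probability at most $e^{-cL}$. Hence, eventually, all $L$-flat triples in $[-L^3,L^3]$ have $z-x\le L^2$.

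Let $G^\pm$ be the event that the first exit of $S^\pm$ from $[-D,L/10]$ is at the top or occurs after time $L^2$. By (5), $P(G^\pm)\le C/L$.

Three favourites must satisfy both $G^-$ and $G^+$. Otherwise, let $w$ be the site at which a bottom exit occurs within $L^2$ steps. Since $V(x-2),V(z+1)\le V(y)+3B+1$, we have
$$\mu(w)\ge e^{D-4B-1}\mu(y)=e\mu(y),\qquad 1/p(y,w)\le L^{\beta'}+CL^2e^{L/10}\le1/\eta_L .$$
This contradicts Lemma 2.

The events $T_L,G^-,G^+$ are independent, and involve only sites within $2L^2+1$ of $y$. If $y>4L^2$, then $y\in Z_L$ implies $r_L>y-3L^2$. This last event involves only sites up to $y-3L^2$, so it is independent of the other three. The case $y<-4L^2$ is similar. By (10) and (12), the total probability of these necessary conditions is at most
$$Cs_LL^{-2}\Big(L^2+\sum_{n\ge0}e^{-cn/L^2}\Big)\le Cs_L .$$

*Transient case.* Here $2\le x<z\le L^2e^{\kappa L}$. Eventually, at every site in this range, at least $\varepsilon e^L/2$ of the first $\lceil e^L\rceil-1$ arrows point right, by Hoeffding's inequality and Borel–Cantelli. Three favourites at an $L$-time therefore require:

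1. $R_L\ge x-1$;
2. $T_L(x,y,z)$;
3. the first $\lceil\varepsilon e^L/2\rceil$ excursions to the right of $z$ all return to $z$.

These events use the arrows in $(-\infty,x-2]$, $[x,z]$ and $[z+1,\infty)$ respectively, so they are independent given $\omega$.

An excursion from $z+1$ fails to return with probability $1/Y_z\ge\varepsilon/Y_{z+1}$. So the third event has $P_\omega$-probability at most $\exp(-ce^L/Y_{z+1})$, which is a function of $(\omega_v)_{v\ge z+2}$. The $P_\omega$-probabilities of the first two events depend on $(\omega_v)_{v\le x-2}$ and $(\omega_v)_{x-1\le v\le z+1}$ respectively. The expectation therefore factorises.

The bound (12) also holds with $x$ fixed and $y,z$ summed, by translation invariance of the bound in Lemma 4(b). By (8) and (11), the total probability is at most
$$C\,\mathbb ER_L\cdot s_L\cdot e^{-\kappa L}\le Cs_L. \qquad∎$$

## 5. Lower bounds

First, $K\ge2$ almost surely. Passing from one unique favourite to another requires a tie. So $K=1$ would make some site $v$ a favourite at all large times. Lemma 2 would then give $\mu(w)\le\mu(v)$ for every $w$, which is impossible because $\inf V=-\infty$.

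From now on, assume $I=\infty$. It remains to prove $K\ge3$.

### 5.1 Good triples

For real $L\ge1$, call a triple *$L$-good* if

* (G1) $\gamma\ge1/L$ and $\Delta\le e^{-L}$;
* (G2) $\mu(v)\le e^{-\eta_L}\mu(y)$ for all $v\in(x,z)\setminus\{y\}$;
* (G3) $\omega_{x-1}\ge\frac12\ge\omega_{z+1}$.

An $L$-good triple is determined by its middle site. By (2) and (3), it satisfies $y-x,\ z-y\le3L^2$, and $V$ oscillates by $O(\log L)$ on $[x-2,z+1]$. Let $q_L$ be the probability that $0$ is the middle of an $L$-good triple.

**Lemma 8.** *We have $\sum_{L\in\mathbb N}q_L/L=\infty$, and $\sum_kq_{A^k}=\infty$ for every integer $A\ge2$.*

*Proof.* For $t\ge1$, let $\mathcal A_t$ be the set of triples $(x,0,z)$ with $1/\gamma\le t\le\log(1/\Delta)$. Then
$$I=\int_1^\infty E\#\mathcal A_t\,\frac{dt}t .$$
Let $J(x,z)$ be the set of $t\ge1$ for which $(x,0,z)$ satisfies
$$\gamma\ge1/t,\qquad\Delta\le e^{-t/4},\qquad \mu(v)\le\exp(-e^{-t})\mu(0)\ \text{ for }v\in(x,z)\setminus\{0\}.$$
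This is an interval determined by $\omega_{x-1},\dots,\omega_{z+1}$. It is empty unless $\Delta\le1$.

Suppose $\mathcal A_t\ne\emptyset$. Let $x'<0<z'$ be the sites nearest to $0$ on each side with $\mu\ge\exp(-e^{-t})\mu(0)$. Every $(x,0,z)\in\mathcal A_t$ has $x\le x'$ and $z\ge z'$. Consequently $\gamma(x',0,z')\ge1/t$ and $\Delta(x',0,z')\le2e^{-t}\le e^{-t/4}$. So $t\in J(x',z')$.

Let $S^\pm$ be the outer walks of $(x',0,z')$. Applying (3) to both triples gives
$$\#\mathcal A_t\le(2+N(S^-))(1+N(S^+)).$$
Sum over the possible values of $x',z'$ and use independence. This gives $E\#\mathcal A_t\le C\sum_{x<0<z}P(t\in J(x,z))$, and therefore
$$\sum_{x<0<z}E\int_{J(x,z)}\frac{dt}t=\infty. \tag{13}$$

If $L/5$ and $4L$ both belong to $J(x,z)$, then (G1) and (G2) hold. These $L$ form an interval whose logarithmic length is at least that of $J(x,z)$ minus $\log20$.

An interval in $[1,\infty)$ of logarithmic length $\ell$ contains at least $\ell/\log A-1$ powers of $A$. The sum of $1/L$ over its integers is at least $\ell-1$. By (4), these bounded losses have finite total expectation. So (13) proves both assertions with (G3) omitted.

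Finally, condition on $\omega_x,\dots,\omega_z$. Conditions (G1) and (G2) are then either impossible or of the form $\omega_{x-1}\ge s$, $\omega_{z+1}\le s'$. Imposing (G3) thus retains at least the fraction $P(\omega_0\ge\frac12)P(\omega_0\le\frac12)$ of the probability. ∎

### 5.2 Valleys

An *$L$-valley* is an interval $(l,r)$ together with an $L$-good triple, its *bottom*, whose five sites lie in $(l,r)$, such that:

* $p(v,y)\ge\eta_L$ for all $v\in(l,r)\setminus\{y\}$;
* $\mu(v)\le e^{-\eta_L}\mu(y)$ for all $v\in(l,r)$ other than the five sites.

We use two properties of valleys.

**(V1)** Almost surely, for all large $L$ and all $L$-valleys in $[-e^{L^2},e^{L^2}]$, whenever $\xi(n,y)\ge e^L$, every site of the valley other than the five sites has local time below $\xi(n,y)$. This is Lemma 2 with $w=y$.

**(V2)** If each of several $L$-valleys contains the middle sites of all of them, then they have at most five distinct bottoms. Indeed, take the bottom with the smallest $\mu(y)$. Every other middle site must be one of its five sites.

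Call a path $(S_j)_{0\le j\le n}$ with $S_0=0$ a *ramp* of length $n$ and height $S_n$ if
$$S_j\ge\alpha\quad(1\le j\le n),\qquad S_j-S_i\ge-L/50\quad(0\le i\le j\le n).$$

**Lemma 9.** *Let $L$ be large and let $(x,y,z)$ be $L$-good. If its outer walks form ramps of lengths $n^-,n^+\le L^3$, then $(x-2-n^-,\,z+2+n^+)$ is an $L$-valley.*

*Proof.* For $v$ in this interval and $i$ between $v$ and $y$, we have $V(i)-V(v)\le L/50+O(\log L)$. By (2), $p(v,y)\ge\eta_L$.

By (G3), $\mu(x-1)\ge2e^{-V(x-2)}$. So for $v\le x-2$ in the interval,
$$\mu(v)\le(1+e^{-\alpha})e^{-V(x-2)}\le\tfrac12(1+e^{-\alpha})\,e^{\Delta}\mu(y)\le e^{-\eta_L}\mu(y).$$
The case $v\ge z+2$ is the same, using $\mu(z+1)\ge2e^{-V(z+1)}$. The remaining sites are covered by (G2). ∎

We also need a standard variant of the Borel–Cantelli lemma.

**Lemma 10.** *Let $O_k$ be independent events with $\sum_k\Pr(O_k)=\infty$. Suppose each $H_k$ is independent of $(O_j)_{j\ge k}$. Then $\Pr(H_k\cap O_k\text{ i.o.})\ge\liminf_k\Pr(H_k)$.*

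*Proof.* Decomposing according to the last $k\in[n,n']$ for which $O_k$ occurs gives
$$\Pr\Big(\bigcup_{k=n}^{n'}H_k\cap O_k\Big)\ge\inf_{k\ge n}\Pr(H_k)\cdot\Pr\Big(\bigcup_{k=n}^{n'}O_k\Big).$$
Let $n'\to\infty$, then $n\to\infty$. ∎

### 5.3 The recurrent case

**Ramps.** There is an integer $k_0\ge4$ such that each outer walk forms a ramp of length $k_0L^2$ and height at least $4L$ with probability at least $c/L$.

To see this, require the first two steps to be at least $\alpha$. Then require the walk to leave $[\alpha,L/200]$ at the top, at a time $\zeta\le(k_0-1)L^2$. By (5), the lower bound stated after it, and Markov's inequality, this has probability at least $c/L$ if $k_0$ is large. Finally require
$$|S_{\zeta+j}-S_\zeta-5j/L|\le L/400\qquad(0\le j\le k_0L^2).$$
By Donsker's theorem, this has conditional probability at least $c$. These requirements produce the desired ramp.

**Valleys at infinitely many scales.** Fix an integer $A\ge3$. For large $k$, put
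$$L=A^k,\qquad n=n_k=k_0L^2,\qquad n'=6n_{k-1}<n.$$
Let $O_k$ be the event that both of the following hold.

1. Some $y\in[3n,4n]$ is the middle of an $L$-good triple whose outer walks form ramps of length $n$ and height at least $4L$, and $V$ oscillates by at most $L/50$ on $[n',x-2-n]$.
2. The path $j\mapsto V(-n'-j)-V(-n')$, $0\le j\le n$, never drops by more than $L/50$ below its running maximum, and ends above $4L$.

For a fixed triple, goodness, the two ramps, the oscillation condition and condition 2 involve disjoint sets of sites. The last two have probability at least $c$, by Donsker's theorem. So the expected number of triples satisfying condition 1 is at least $c\,n\,q_LL^{-2}\ge cq_L$. By Lemma 9 and (V2), there are at most five such triples. Hence $P(O_k)\ge cq_{A^k}$.

The event $O_k$ depends on the sites in $(-6n_k,-6n_{k-1}]\cup(6n_{k-1},6n_k]$, so these events are independent. Let $H_k$ be the event that $V$ oscillates by at most $L/50$ on $[-n',n']$. It is independent of $(O_j)_{j\ge k}$, and Kolmogorov's inequality gives $P(H_k)\ge1-C/A^2$. By Lemmas 8 and 10,
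$$P(H_k\cap O_k\text{ i.o.})\ge1-C/A^2. \tag{14}$$

On $H_k\cap O_k$, choose a triple as in condition 1, and put $l=-n'-n$ and $r=z+2+n$. Then $V\ge V(y)+3L$ on $[l,x-2-n]$, and
$$V(i)-V(v)\le4L/50+O(\log L)\qquad(l\le v\le i\le y).$$
Together with Lemma 9, this shows that $(l,r)$ is an $L$-valley.

By (2), the probability of hitting $l$ before $y$ from $0$ is at most $e^{-3L}$, and so are $p(y,l)$ and $p(y,r)$. The walk therefore stays in $(l,r)$ until its $\lfloor e^{2L}\rfloor$-th visit to $y$, except with $P_\omega$-probability at most $3e^{-L}$.

**Three favourites.** Fix $\omega$ in the event in (14), and consider the infinitely many valleys just constructed. By Borel–Cantelli, the confinement above holds for all but finitely many of them.

By Lemma 4(a) with $t=L$, in each valley some $E_m$ with $m\in[e^L,e^{2L}]$ occurs with $P_\omega$-probability at least $c$. These events use the arrows in disjoint intervals $[x-1,z+1]\subset[2n_k,5n_k]$. They are independent, so infinitely many occur.

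At the corresponding times, $x,y,z$ have local time $m$, and $x-1,z+1$ have local time at most $m$. The other sites of the valley have smaller local time by (V1), and sites outside it are unvisited. So $x,y,z$ are favourites. Thus $\mathbb P(K\ge3)\ge1-C/A^2$. Let $A\to\infty$.

### 5.4 The transient case

**A valley in a block.** Put $n=4L^2$ and consider a block $(s,s+5n]$ with $s\ge0$. Call an $L$-good triple with $y\in[s+2n,s+3n]$ *suitable* if:

1. $S^-$ forms a ramp of length $x-2-s$ and height at least $4L$, and $\sum_{i=s}^{x-2}e^{V(i)-V(s)}\le C_1$;
2. $S^+$ first reaches $[L+2,\infty)$ at a time $n^+\le L^2$, and forms a ramp up to that time.

The walk $S^-$ has positive drift, so with positive probability it stays at least $\alpha$ at all positive times. The required length lies in $[n,3n]$. By (6) and the law of large numbers, the conditions on drops and on height fail with probability $o(1)$. The sum in condition 1 is at most $Y_s$. So, for a large constant $C_1$, condition 1 has probability at least $c$.

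The same argument shows that condition 2 has $\tilde P$-probability at least $c$. By (7), its $P$-probability is at least $ce^{-\kappa L}$.

By Lemma 9, a suitable triple is the bottom of the $L$-valley $(s,r)$, where $r=z+2+n^+\le s+5n$. The middle $y'$ of any other suitable triple also lies in $(s,r)$. Otherwise we would have $y'\ge r$, and then $p(y,y')\le p(y,r)\le Ce^{-L}$. This is impossible, because $y$ would lie in the valley of $y'$.

So (V2) applies. The block contains a suitable triple with probability at least $c\,n\,q_Le^{-\kappa L}$.

**A tie in the valley.** Run the walk from $s+1$ using the arrows of the block. Let $O$ be the event that, for some suitable triple and some $m\in W_L$, it realises $E_m$ before leaving $(s,r)$. This event depends only on the data in the block.

Given $\omega$ and a suitable triple, the following three events together imply $O$.

* The walk reaches $x-1$ before $s$, and none of the first $\lfloor e^{L+1}\rfloor$ subsequent excursions to the left of $x-1$ hits $s$. By (2), this has probability at least $C_1^{-1}(1-e^{L+1}e^{-4L})$.
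* The trace on the five sites satisfies $E_m$ for some $m\in W_L$. By Lemma 4(a) with $t=1$, this has probability at least $c/L$.
* None of the first $\lfloor e^{L+1}\rfloor$ excursions to the right of $z+1$ hits $r$. By (2), this has probability at least $1-e^{L+1}e^{-L-2}$.

They use disjoint sets of arrows, so they are independent. Hence
$$\mathbb P(O)\ge c\,n\,e^{-\kappa L}q_L/L .$$

**Three favourites.** Fix $\lambda>0$. For each large $L$, place at least $c\lambda e^{\kappa L}/n$ disjoint blocks of scale $L$ in $(\lambda e^{\kappa(L-1)},\lambda e^{\kappa L}]$. List all the blocks from left to right. Their events $O$ are independent, and by Lemma 8 their probabilities have infinite sum.

For a block $(s,s+5n]$ of scale $L$, let $H$ be the event that all local times are below $e^L$ when $X$ first hits $s+1$. It depends only on the data at sites $\le s$. By (8),
$$\mathbb P(H^c)\le\sum_{v=0}^s\mathbb P(\xi(\infty,v)\ge e^L)+\mathbb P\big(\sup_{v<0}\xi(\infty,v)\ge e^L\big)\le C\lambda+o(1).$$
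By Lemma 10, with probability at least $1-C\lambda$, the event $H\cap O$ occurs for infinitely many blocks.

When $X$ first hits $s+1$, the arrows of the block are unused. So on $H\cap O$, the walk $X$ realises the tie described by $O$. At that time, sites $\le s$ have local time below $e^L$ and sites $\ge r$ are unvisited. The sites of the valley are controlled by $E_m$ and (V1). Hence $x,y,z$ are favourites, and $\mathbb P(K\ge3)\ge1-C\lambda$. Let $\lambda\to0$.

Together with Propositions 6 and 7, this proves the Theorem. ∎

## 6. Proof of the Corollary

**(a)** With positive probability, the sequence $\log\rho_v$ repeats the word $a_1,\dots,a_k$ on any given long interval. There $\mu$ is $k$-periodic. Choose the phase so that its maximum is attained at $0$. Then $\Delta(-k,0,k)=0$, so $I=\infty$.

**(b)** Let $\delta\le1$ and condition on $\omega_{x+1},\dots,\omega_{z-1}$. These determine $\mu(0)$ and the potential on $[x,z-1]$. By (3), the event $\Delta(x,0,z)\le\delta$ requires $V\ge-D$ on $[x,z-1]$ and $V(x),V(z-1)\le D$. The probabilities of these requirements have a finite sum over $x<0<z$, since $EN(S)\le C$.

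Moreover,
$$\mu(x)=e^{-V(x)}/\omega_x,\qquad \mu(z)=e^{-V(z-1)}/(1-\omega_z).$$
So the event also confines each of $\omega_x$ and $\omega_z$ to a known interval of length at most $2\delta$. Hence $\sum_{x<0<z}P(\Delta(x,0,z)\le\delta)\le CQ(\delta)^2$. Since $\gamma\le1$,
$$I\le C\int_1^\infty Q(e^{-t})^2\,\frac{dt}t<\infty .$$

**(c)** The rational case follows from (a). Suppose $b/a$ is irrational and not Liouville. Then $|ib-ja|\ge c(i+j)^{-C}$ for all nonnegative integers $i,j$, not both zero.

In any triple, two sites $u\ne v$ have $\omega_u=\omega_v$. Therefore
$$\Delta\ge|\log(\mu(u)/\mu(v))|=|V(u)-V(v)|\ge c(z-x)^{-C}.$$
On $\{\Delta\le1\}$, (3) gives $\gamma\le C(z-x)^{-1/2}$. So $\gamma\log(1/\Delta)$ is bounded above, and (4) gives $I<\infty$. This covers Lebesgue-almost every $(a,b)$.

For Sinai's walk, the values $-a$ and $b$ have probabilities $b/(a+b)$ and $a/(a+b)$. Each term of $I$ is then a continuous function of $(a,b)$ with values in $[0,\infty]$. Hence $I$ is lower semicontinuous, and $\{I=\infty\}=\bigcap_N\{I>N\}$ is a $G_\delta$ set. It is dense because it contains all pairs with rational ratio. ∎
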